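\documentclass[11pt]{amsart}

\usepackage{enumerate}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[margin=1.2in]{geometry}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{re}{Remark}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Isoperimetry for AF manifolds in all dimensions]
{Isoperimetry for asymptotically flat manifolds with positive ADM mass in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M^n,g)$, $n\geq3$, be an asymptotically flat manifold with integrable scalar curvature $R$ and ADM mass $m>0$. We show that its large isoperimetric regions are close to centered coordinate balls, and that they are unique for all volumes outside a set of finite logarithmic measure. They are unique for all large volumes if $\limsup |x|^nR<2n(n-1)m$, and they are bounded by the leaves of the canonical foliation if $R=o(|x|^{-n})$. The size of the exceptional set and the constant $2n(n-1)$ are optimal, even when $R\geq0$. The proof rests on a sharp isoperimetric inequality which holds without a sign condition on $R$ or $m$. It shows that Huisken's isoperimetric mass equals $\max\{m,0\}$ in every dimension.
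\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a smooth, connected, complete Riemannian manifold of dimension $n\geq3$, possibly with compact boundary. We call it asymptotically flat if its scalar curvature $R$ is integrable and the complement of a compact set $K$ carries a chart
\[
M\setminus K\cong\R^n\setminus\overline{B_{\frac12}(0)}
\]
in which $g_{ij}=\delta_{ij}+\sigma_{ij}$ with
\begin{equation}\label{AF}
|\sigma|+|x||\partial\sigma|+|x|^2|\partial^2\sigma|=O(|x|^{-\tau})
\qquad\text{for some }\tau>\frac{n-2}{2}.
\end{equation}
Writing $\omega$ for the area of the unit sphere $S^{n-1}$, the ADM mass \cite{ADM} is
\[
m=\lim_{t\to\infty}\frac{1}{2(n-1)\omega\, t}\int_{\{|x|=t\}}\sum_{i,j=1}^n(\partial_ig_{ij}-\partial_jg_{ii})x^j .
\]

Huisken and Yau \cite{HY} found a foliation by stable constant mean curvature (CMC) spheres in the end of a 3-manifold that is asymptotic to Schwarzschild with positive mass. For general asymptotics this \emph{canonical foliation} was constructed by Nerz \cite{Nerz} in dimension three and by Eichmair and Koerber \cite{EK1} in all dimensions.

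\begin{thm}[\cite{EK1}]\label{thm:EK}
Let $(M^n,g)$ be asymptotically flat with $m>0$. Suppose that $\partial^3\sigma=O(|x|^{-3-\tau})$ and $R=o(|x|^{-n})$. Then the complement of a compact set is foliated by stable CMC spheres, which converge after rescaling to the centered unit sphere.
\end{thm}

We are concerned with the relation between these spheres and the isoperimetric problem. By a region we mean a set $\Omega\subset M$ of finite volume $V(\Omega)$ and finite perimeter $P(\Omega)$, considered up to null sets. If $\partial M\neq\emptyset$, we attach an open collar to $M$ and let $P(\Omega)$ be the perimeter of the union of $\Omega$ and the collar. For a smooth region containing $\partial M$ this is the area of $\partial\Omega\setminus\partial M$. The isoperimetric profile is
\[
A(V)=\inf\{P(\Omega):\ V(\Omega)=V\},
\]
and a region attaining the infimum is called isoperimetric. The volume radius $\rho$ of $V$ is defined by $V=\omega\rho^n/n$.

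Bray \cite{Bray} solved the isoperimetric problem in the Schwarzschild manifold. Eichmair and Metzger \cite{EM1,EM2} proved that large isoperimetric regions are unique, in any dimension, when $g$ is asymptotic to Schwarzschild with $m>0$. The study of general asymptotics is tied to the following notion of Huisken \cite{Huisken}; for $n>3$ we use the normalization found in \cite{GH}.

\begin{defn}
For a smooth bounded region with $P(\Omega)=\omega s^{n-1}$, put
\[
m_{iso}(\Omega)=\frac{2}{\omega s^2}\Big(V(\Omega)-\frac{\omega}{n}s^n\Big).
\]
The isoperimetric mass $m_{iso}(M,g)$ is the supremum of $\limsup_{i}m_{iso}(\Omega_i)$ over all exhaustions $\{\Omega_i\}$ of $M$ by such regions.
\end{defn}

Let $n=3$. An observation of Miao in the work of Fan, Shi and Tam \cite{FST} gives $m_{iso}\geq m$. Equality for $R\geq0$ was proven by Jauregui and Lee \cite{JL} and by Chodosh, Eichmair, Shi and Yu \cite{CESY}. Jauregui, Lee and Unger \cite{JLU} noticed that $m_{iso}\geq0$ always holds. It is also shown in \cite{CESY} that large isoperimetric regions are centered when $R\geq0$ and $m>0$. With a fill-in argument, Yu then treated scalar curvature of either sign.

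\begin{thm}[\cite{Yu}]\label{thm:Yu}
Let $(M^3,g)$ be asymptotically flat with $m>0$ and $R=O(|x|^{-\frac52-\tau})$. Then every sufficiently large volume is enclosed by exactly one isoperimetric region, and this region is bounded by a leaf of the canonical foliation.
\end{thm}

The same conclusion is stated in \cite{CESY,Yu} under the hypothesis $R\geq0$; we return to this in Remark \ref{re:correction}. Less is known for general asymptotics when $n>3$. Carlotto, Chodosh and Eichmair \cite{CCE} proved that large isoperimetric regions exist if $m>0$. Assuming also $n\leq7$, $\tau>n-3$ and $R\geq0$, Eichmair and Koerber \cite{EK2} showed that these regions either contain or avoid a given compact subset of the interior of $M$.

Our main theorem describes large isoperimetric regions in all dimensions and for all decay rates in \eqref{AF}. Set
\[
c_n=2(n-1)\,\omega\Big/\int_{S^{n-1}}|\theta_1|\,d\theta ,
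\]
so that $c_3=8$ and $c_n<2n(n-1)$.

\begin{thm}\label{mainthm}
Let $(M^n,g)$, $n\geq3$, be asymptotically flat with $m>0$. There is $V_0>0$ with the following properties.
\begin{enumerate}[\rm(1)]
\item Isoperimetric regions exist for every volume $V>V_0$. Each of them is the compact region enclosed by a smooth CMC sphere $\{\rho(1+u(\theta))\theta:\theta\in S^{n-1}\}$, where $\|u\|_{C^2}\to0$ uniformly as $V\to\infty$.
\item There is a set $Z\subset(V_0,\infty)$ with $\int_Z\frac{dV}{V}<\infty$ such that the isoperimetric region $\Omega_V$ is unique for every $V\in(V_0,\infty)\setminus Z$. For these $V$, the region $\Omega_V$ contains all isoperimetric regions with volume in $(V_0,V)$ and is contained in all those of larger volume.
\item If
\begin{equation}\label{cond:unique}
\limsup_{|x|\to\infty}|x|^nR<2n(n-1)\,m,
\end{equation}
then $\Omega_V$ is unique for every $V>V_0$ and depends smoothly on $V$.
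\item If
\begin{equation}\label{cond:foliate}
\limsup_{|x|\to\infty}|x|^n|R|<c_n\,m,
\end{equation}
then the spheres $\partial\Omega_V\setminus\partial M$, $V>V_0$, form a smooth foliation of the complement of a compact set. In the setting of Theorem \ref{thm:EK} or Theorem \ref{thm:Yu}, this is the canonical foliation.
\end{enumerate}
\end{thm}

Parts (1) and (2) need no condition on $R$ beyond integrability, and part (3) needs no lower bound. For $n=3$, the hypothesis of Theorem \ref{thm:Yu} forces $|x|^3R\to0$, whereas (3) and (4) allow $\limsup|x|^3R<12m$ and $\limsup|x|^3|R|<8m$, respectively.

One would like to have uniqueness and the foliation property with no extra hypothesis. This is false, and each of (2), (3) and (4) is sharp.

\begin{thm}\label{thm:sharp}
Let $n\geq3$.
\begin{enumerate}[\rm(1)]
\item Let $Z\subset[1,\infty)$ be any closed unbounded set with $\int_Z\frac{dV}{V}<\infty$. There is a rotationally symmetric asymptotically flat metric on $\R^n$ without closed minimal hypersurfaces such that
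\[
m>0,\qquad R\geq0,\qquad\limsup_{|x|\to\infty}|x|^nR=2n(n-1)\,m,
\]
and such that every large $V\in Z$ is the volume of infinitely many isoperimetric regions. For $Z=\{e^j:j\in\mathbb N\}$ we can also arrange that $\partial^k\sigma=O(|x|^{-\tau-k})$ for all $k\geq0$ and all $\tau<n-2$.
\item For every $c>c_n$ there is an asymptotically flat metric on $\R^n$ with $m>0$ and $\limsup|x|^n|R|<c\,m$ whose large isoperimetric regions are unique, but which has pairs of isoperimetric regions of arbitrarily large volume whose boundaries cross.
\end{enumerate}
\end{thm}

\begin{re}\label{re:correction}
By Theorem \ref{thm:sharp}(1), nonnegative integrable scalar curvature does not imply uniqueness for all large volumes, even for $n=3$. So the uniqueness assertions for $R\geq0$ in \cite[Theorem 1.1]{CESY} and \cite[Theorem 1.6]{Yu}, as stated in the arXiv versions, need a further hypothesis such as \eqref{cond:unique}. The centering results of those papers are not affected. The hypothesis is needed in the last step, where the uniqueness of nearly centered stable CMC spheres is quoted; compare the assumption $R=o(|x|^{-n})$ in \cite{EK1}.
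\end{re}

\begin{re}
By Theorem \ref{mainthm}(1), isoperimetric regions of diverging volume exhaust $M$ whenever $m>0$. Hence no noncompact area-minimizing boundary arises as their limit. This covers the range $\frac{n-2}{2}<\tau\leq n-3$ left open in \cite{EK2}, as well as the dimensions $n\geq8$.
\end{re}

The first step in the proof is a sharp isoperimetric inequality.

\begin{thm}\label{thm:profile}
Let $(M^n,g)$, $n\geq3$, be asymptotically flat with mass $m\in\R$. Then
\[
A(V)=\omega\rho^{n-1}-\frac{(n-1)\omega}{2}\max\{m,0\}\,\rho+o(\rho)\qquad\text{as }V\to\infty .
\]
\end{thm}

\begin{cor}\label{cor:mass}
Every asymptotically flat manifold satisfies $m_{iso}(M,g)=\max\{m,0\}$.
\end{cor}

The arguments in \cite{JL,CESY,Yu} depend on the Hawking mass and are three-dimensional. We use neither geometric flows nor the positive mass theorem. Instead, we compare an arbitrary region with a coordinate ball by means of the strong quantitative isoperimetric inequality of Fusco and Julin \cite{FJ}. A Hardy-type estimate absorbs the errors into the Euclidean isoperimetric deficit, even if the boundary runs through the core of $M$. This gives Theorem \ref{thm:profile} and the centering. We then apply the Lyapunov--Schmidt reduction of \cite{BE,CE,EK1}, with estimates that use only two derivatives of the metric. It shows that two nearly centered CMC spheres which cross must trap a definite amount of scalar curvature between them. A covering argument then gives part (2) of Theorem \ref{mainthm}.

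There is a parallel for manifolds with nonnegative Ricci curvature, Euclidean volume growth and quadratic curvature decay. There Antonelli, Pozzetta and Semola \cite{APS} proved uniqueness for a set of volumes of density one at infinity, and showed that it may fail for arbitrarily large volumes.

The paper is organized as follows. In Section 2 we prove Theorem \ref{thm:profile} with a remainder term. In Section 3 we show that large isoperimetric regions exist and are centered. Section 4 contains a balancing formula for CMC spheres. Theorems \ref{mainthm} and \ref{thm:sharp} are proven in the last two sections.

\section{Comparing a region with a coordinate ball}

Decreasing $\tau$ if necessary, we assume from now on that
\begin{equation}\label{tau}
\frac{n-2}{2}<\tau<\frac{n-1}{2}.
\end{equation}
In particular $\tau<n-2$. We write $M_t$ for the compact region enclosed by $\{|x|=t\}$ and put
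\[
\fm=2(n-1)\omega\,m .
\]
On $\R^n$, all operations and integrals are Euclidean unless a metric is indicated. The Euclidean volume and perimeter are $|E|$ and $P_\delta(E)$. The constants $c,C>0$ may change from line to line.

Fix a smooth function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For a large number $L$, to be chosen below, define on $\R^n$
\[
h=\chi(|x|/L)\,\sigma,\qquad\hat g=\delta+h,\qquad w=(L^2+|x|^2)^{\frac12}.
\]
Then
\begin{equation}\label{hdecay}
|\partial^jh|\leq Cw^{-\tau-j}\quad(j=0,1,2),\qquad\text{with $C$ independent of $L$.}
\end{equation}
Let $\cR=\dv\dv h-\Delta\tr h$ be the linearized scalar curvature. At infinity we have $\cR=R+O(|x|^{-2-2\tau})$. By \eqref{tau} and the definition of the mass,
\begin{equation}\label{totalR}
\cR\in L^1(\R^n)\qquad\text{and}\qquad\int_{\R^n}\cR=\fm .
\end{equation}

We begin with balls. For centered balls, computations of the following kind go back to \cite{FST}. Given $a\in\R^n$ and $\lambda>0$, write
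\[
r=|x-a|,\qquad X=\frac{x-a}{r},\qquad B=B_\lambda(a),
\]
and set
\[
Q(a,\lambda)=\frac12\int_{\partial B}\big(\tr h-h(X,X)\big)-\frac{n-1}{2\lambda}\int_B\tr h .
\]

\begin{lm}\label{lm:ball}
As $\lambda\to\infty$, uniformly in $a\in\R^n$,
\[
Q(a,\lambda)=-\frac{\fm}{4}\lambda\Big(1-\frac{|a|^2}{\lambda^2}\Big)_++o(\lambda).
\]
\end{lm}

\begin{proof}
Two integrations by parts give
\begin{align*}
\int_B\frac{\lambda^2-r^2}{2}\,\cR&=\int_B(x-a)\cdot(\dv h-\nabla\tr h)\\
&=\lambda\int_{\partial B}\big(h(X,X)-\tr h\big)+(n-1)\int_B\tr h=-2\lambda Q(a,\lambda).
\end{align*}
The function $y\mapsto(1-|y|^2)_+$ is $2$-Lipschitz with values in $[0,1]$. So \eqref{totalR} implies
\[
\Big|\frac4\lambda Q(a,\lambda)+\fm\Big(1-\frac{|a|^2}{\lambda^2}\Big)_+\Big|
\leq\int_{\R^n}\min\Big\{1,\frac{2|x|}{\lambda}\Big\}|\cR|\to0 .\qedhere
\]
\end{proof}

We need the following result of Fusco and Julin \cite[Theorem 1.1]{FJ}.

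\begin{thm}\label{thm:FJ}
Let $E\subset\R^n$ be a set of finite perimeter with $|E|=\omega\lambda^n/n$, outer normal $\nu$, and deficit $D=P_\delta(E)-\omega\lambda^{n-1}$. There is $a\in\R^n$ such that
\begin{equation}\label{FJ}
\int_{\partial^*E}|\nu-X|^2+\lambda^{-n-1}|E\Delta B|^2\leq C(n)\,D .
\end{equation}
\end{thm}

The next lemma is the main estimate of this section. Note that it does not restrict the position of $a$. We abbreviate
\[
\Theta=\lambda^{n-1-2\tau}.
\]
By \eqref{tau}, $\Theta\to\infty$ and $\Theta=o(\lambda)$ as $\lambda\to\infty$.

\begin{lm}\label{lm:hardy}
Let $E$, $\lambda$, $D$ and $a$ be as in Theorem \ref{thm:FJ}. With $C=C(n,\tau)$, we have
\begin{align}
\int_{\partial^*E}w^{-2\tau}&\leq C\Theta+CL^{-2\tau}D,\label{H1}\\
\int_{\partial^*E}w^{-\tau}|\nu-X|+\int_{E\Delta B}\big(w^{-1-\tau}+r^{-1-\tau}+\lambda^{-1-\tau}\big)&\leq C\sqrt{\Theta D}+CL^{-\tau}D.\label{H2}
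\end{align}
\end{lm}

\begin{proof}
We apply the divergence theorem on sets of finite volume and perimeter to bounded vector fields which are smooth away from $a$ and have derivative $O(1+r^{-1})$. This is justified by cutting off near $a$ and near infinity. We also use the rearrangement bound
\begin{equation}\label{rearr}
\int_E|x-x_0|^{-s}\leq\frac{\omega}{n-s}\lambda^{n-s}\qquad(0<s<n,\ x_0\in\R^n).
\end{equation}

\textbf{Step 1.} Since $1=X\cdot\nu+\frac12|\nu-X|^2$ and $w\geq L$,
\[
\int_{\partial^*E}w^{-2\tau}\leq\int_E\dv(w^{-2\tau}X)+CL^{-2\tau}D
\leq C\int_E\big(|x|^{-1-2\tau}+r^{-1-2\tau}\big)+CL^{-2\tau}D .
\]
As $1+2\tau<n$, this gives \eqref{H1}. The bound for the boundary integral in \eqref{H2} follows from \eqref{H1}, \eqref{FJ} and the Cauchy--Schwarz inequality.

\textbf{Step 2.} By \eqref{FJ}, $\lambda^{-1-\tau}|E\Delta B|\leq C\sqrt{\Theta D}$. This also controls the integral of $r^{-1-\tau}$ over the part of $E\Delta B$ where $r\geq\lambda/2$. Using $|E|=|B|$ and $\dv X=(n-1)/r$, we have
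\[
(n-1)\int_{E\Delta B}\Big|\frac1r-\frac1\lambda\Big|=\int_B\dv X-\int_E\dv X=\frac12\int_{\partial^*E}|\nu-X|^2-D\leq CD .
\]
On $G=(E\Delta B)\cap\{r<\lambda/2\}$ we have $\frac1r\leq2|\frac1r-\frac1\lambda|$. Therefore
\[
\int_Gr^{-1-\tau}\leq\Big(\int_Gr^{-1}\Big)^{\frac12}\Big(\int_Br^{-1-2\tau}\Big)^{\frac12}\leq C\sqrt{\Theta D}.
\]

\textbf{Step 3.} It remains to estimate the integral of $w^{-1-\tau}$. Consider
\[
Y=w^{-1-\tau}x^\top,\qquad x^\top=x-(x\cdot X)X .
\]
Then $Y\cdot X=0$ and $|Y|\leq w^{-\tau}$. Moreover,
\begin{align*}
\dv Y&=w^{-1-\tau}\Big(n-1-(n-1)\frac{x\cdot X}{r}-(1+\tau)\frac{|x^\top|^2}{w^2}\Big)\\
&\geq(n-2-\tau)w^{-1-\tau}-(n-1)\frac{w^{-\tau}}{r}
\geq\frac{n-2-\tau}{2}\,w^{-1-\tau}-Cr^{-1-\tau},
\end{align*}
by Young's inequality and $\tau<n-2$. Up to a null set, the reduced boundary of $E\Delta B$ lies in $\partial^*E\cup\partial B$, and $Y$ is tangent to $\partial B$. Hence
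\[
\int_{E\Delta B}\dv Y\leq\int_{\partial^*E}|Y\cdot(\nu-X)|\leq\int_{\partial^*E}w^{-\tau}|\nu-X| .
\]
Together with Steps 1 and 2, this proves \eqref{H2}.
\end{proof}

\begin{lm}\label{lm:compare}
If $L$ is large enough, then for all $E$, $\lambda$, $D$, $a$ as in Theorem \ref{thm:FJ},
\begin{equation}\label{compare}
\Big|P_{\hat g}(E)-\omega\lambda^{n-1}-\frac{n-1}{\lambda}\big(V_{\hat g}(E)-|E|\big)-D-Q(a,\lambda)\Big|\leq\frac D2+C\Theta .
\end{equation}
\end{lm}

\begin{proof}
By \eqref{hdecay}, the constants in this proof do not depend on $L$. Expanding the area and volume elements and using \eqref{rearr}, we get
\begin{align*}
P_{\hat g}(E)&=P_\delta(E)+\frac12\int_{\partial^*E}\big(\tr h-h(\nu,\nu)\big)+O\Big(\int_{\partial^*E}w^{-2\tau}\Big),\\
V_{\hat g}(E)&=|E|+\frac12\int_B\tr h+O\Big(\int_{E\Delta B}w^{-\tau}\Big)+O(\lambda\Theta).
\end{align*}
Let $W=(\tr h)X-h(X,\cdot)$. Then
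\[
|\tr h-h(\nu,\nu)-W\cdot\nu|\leq Cw^{-\tau}|\nu-X|,\qquad|\dv W|\leq C(w^{-1-\tau}+r^{-1-\tau}),
\]
and the divergence theorem gives
\[
\Big|\int_{\partial^*E}W\cdot\nu-\int_{\partial B}\big(\tr h-h(X,X)\big)\Big|\leq\int_{E\Delta B}|\dv W| .
\]
Also $\lambda^{-1}w^{-\tau}\leq w^{-1-\tau}+\lambda^{-1-\tau}$. By Lemma \ref{lm:hardy}, the left side of \eqref{compare} is thus at most $C(\Theta+\sqrt{\Theta D}+L^{-\tau}D)$. Choose $L$ with $CL^{-\tau}\leq\frac14$ and apply Young's inequality.
\end{proof}

We now fix $L$, and let all constants depend on $(M,g)$ and $L$. To a region $\Omega\subset M$ we associate the set
\[
E=B_{3L}(0)\cup\big(\Omega\cap\{|x|\geq3L\}\big)\subset\R^n,
\]
together with $\lambda$, $D$ and $a$ from Theorem \ref{thm:FJ}.

\begin{pro}\label{pro:stability}
Let $\Omega$ be a region with volume radius $\rho$. As $\rho\to\infty$, uniformly in $\Omega$, we have $\lambda/\rho\to1$ and
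\begin{equation}\label{stability}
P(\Omega)\geq\omega\rho^{n-1}-\frac{\fm}{4}\rho\Big(1-\frac{|a|^2}{\lambda^2}\Big)_++\frac D2-o(\rho).
\end{equation}
For $\Omega=M_t$ we have
\begin{equation}\label{centered}
P(M_t)=\omega\rho^{n-1}-\frac{\fm}{4}\rho+o(\rho).
\end{equation}
\end{pro}

\begin{proof}
Since $\hat g=g$ on $\{|x|\geq2L\}$,
\[
P_{\hat g}(E)\leq P(\Omega)+C,\qquad|V_{\hat g}(E)-V(\Omega)|\leq C .
\]
By \eqref{rearr}, $V(\Omega)-|E|=O(\lambda^{n-\tau})$. So $\lambda/\rho\to1$, and Taylor's formula gives
\[
\omega\rho^{n-1}=\omega\lambda^{n-1}+\frac{n-1}{\lambda}\big(V(\Omega)-|E|\big)+O(\Theta).
\]
Now \eqref{stability} follows from Lemmas \ref{lm:ball} and \ref{lm:compare}. If $\Omega=M_t$ with $t>3L$, then $D=0$, $a=0$ and $P_{\hat g}(E)=P(\Omega)$. The same two lemmas then give \eqref{centered}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
The lower bound follows from \eqref{stability}. For the upper bound we use \eqref{centered} if $m\geq0$. If $m<0$, we use coordinate balls of volume $V$ whose centers tend to infinity; they give $A(V)\leq\omega\rho^{n-1}+C$.
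\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mass}]
We have $m_{iso}(\Omega)=\frac2n(\rho^ns^{-2}-s^{n-2})$, which decreases in $s$. If $P(\Omega)=\omega\rho^{n-1}-\frac{(n-1)\omega}{2}m'\rho+o(\rho)$, then $s=\rho-\frac{m'}{2}\rho^{3-n}+o(\rho^{3-n})$ and $m_{iso}(\Omega)=m'+o(1)$. So Theorem \ref{thm:profile} gives $m_{iso}(M,g)\leq\max\{m,0\}$, and \eqref{centered} gives $m_{iso}(M,g)\geq m$.

To see that $m_{iso}(M,g)\geq0$ we argue as in \cite{JLU}. Add to $M_j$ a coordinate ball of radius $j^n$ that is far enough away. The union has perimeter $\omega\rho^{n-1}+o(\rho)$, and a subsequence of these regions is an exhaustion.
\end{proof}

\section{Existence and centering of isoperimetric regions}

In the rest of the paper we assume $m>0$.

\begin{lm}\label{lm:L1}
As $V\to\infty$, the regions with $V(\Omega)=V$ and $P(\Omega)\leq A(V)+1$ satisfy $V(\Omega\Delta M_\rho)=o(\rho^n)$ uniformly.
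\end{lm}

\begin{proof}
By \eqref{stability} and Theorem \ref{thm:profile},
\[
\frac{\fm}{4}\rho\min\Big\{1,\frac{|a|^2}{\lambda^2}\Big\}+\frac D2\leq o(\rho).
\]
Hence $a=o(\rho)$ and $D=o(\rho)$. The claim follows from \eqref{FJ} and $\lambda/\rho\to1$.
\end{proof}

\begin{lm}\label{lm:lip}
There are $c,C>0$ such that, for all large $V$ and every region $\Omega'$ with $|V(\Omega')-V|\leq cV$,
\begin{equation}\label{penal}
A(V)\leq P(\Omega')+\frac C\rho\,|V(\Omega')-V| .
\end{equation}
\end{lm}

\begin{proof}
Let $\Omega$ be as in Lemma \ref{lm:L1}. Fix $\varphi\in C_c^\infty((\frac12,2))$ with $\varphi(1)=1$, and let $\phi_s$ be the flow of $\zeta=\varphi(|x|/\rho)\,x$. By Lemma \ref{lm:L1}, the function $v(s)=V(\phi_s(\Omega))$ satisfies
\[
v'(0)=\int_\Omega\dv_g\zeta\,dV_g=(\omega+o(1))\rho^n,\qquad|v''|\leq C\rho^n .
\]
Since $|\nabla^g\zeta|\leq C$, we also have $P(\phi_s(\Omega))\leq P(\Omega)+C|s|\rho^{n-1}$ for $|s|\leq1$. Letting $P(\Omega)\to A(V)$, we obtain
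\[
A(V')\leq A(V)+\frac C\rho|V'-V|\qquad\text{whenever }|V'-V|\leq2cV,
\]
for some $c\in(0,\frac14)$. Exchanging the roles of $V$ and $V'=V(\Omega')$ gives \eqref{penal}.
\end{proof}

\begin{pro}\label{pro:shape}
Part {\rm(1)} of Theorem \ref{mainthm} holds.
\end{pro}

\begin{proof}
We use the standard non-sharp isoperimetric inequality of an asymptotically flat manifold,
\begin{equation}\label{rough}
c\,V(F)^{\frac{n-1}{n}}\leq\mathcal H^{n-1}_g(\partial^*F)\qquad\text{for all regions }F\subset M,
\end{equation}
where $\partial^*F$ includes any part that lies on $\partial M$.

\textbf{Step 1: Existence.} This is known for horizon boundary \cite{CCE}; we include the short argument. Fix a large $V$ and a minimizing sequence $\Omega_j$. After passing to a subsequence, $\Omega_j\to\Omega$ in $L^1_{loc}$. By Lemma \ref{lm:L1}, the lost volume $v=V-V(\Omega)$ is $o(\rho^n)$.

Given $\varepsilon>0$, take $T$ with $V(\Omega\setminus M_T)<\varepsilon$. For large $j$, the coarea formula gives $t_j\in(T,T+1)$ such that $\Omega_j\cap\{|x|=t_j\}$ has area at most $C\varepsilon$. Apply \eqref{rough} to $\Omega_j\setminus M_{t_j}$ and use lower semicontinuity of the perimeter inside $M_T$. Letting $j\to\infty$, $T\to\infty$ and $\varepsilon\to0$, we find
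\[
P(\Omega)+c\,v^{\frac{n-1}{n}}\leq A(V)\leq P(\Omega)+\frac C\rho\,v,
\]
where the second inequality is \eqref{penal}. Since $v=o(\rho^n)$, this forces $v=0$ for large $V$. Thus $\Omega$ is isoperimetric.

\textbf{Step 2: Every large isoperimetric region satisfies $M_{\rho/2}\subset\Omega\subset M_{2\rho}$.} For $t\in[\rho/2,\rho]$ put $F_t=M_t\setminus\Omega$ and $f(t)=V(F_t)$. By Lemma \ref{lm:L1}, $f=o(\rho^n)$. Applying \eqref{penal} to $\Omega\cup M_t$ and using \eqref{rough}, we get for almost every $t$
\[
c\,f^{\frac{n-1}{n}}\leq\mathcal H^{n-1}_g(\partial^*F_t)\leq2\,\mathcal H_g^{n-1}(\{|x|=t\}\setminus\Omega)+\frac C\rho f\leq Cf'+\frac C\rho f .
\]
The last term can be absorbed on the left. If $f(\rho/2)>0$, then $(f^{1/n})'\geq c$ almost everywhere on $[\rho/2,\rho]$, which contradicts $f(\rho)=o(\rho^n)$. So $M_{\rho/2}\subset\Omega$. The other inclusion follows in the same way, with $F_t=\Omega\setminus M_t$ and the competitor $\Omega\cap M_t$ for $t\in[\rho,2\rho]$.

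\textbf{Step 3: Regularity.} Let $\Omega_j$ be isoperimetric with $\rho_j\to\infty$, let $E_j\subset\R^n$ be the associated sets, and put $G_j=\rho_j^{-1}E_j$. Then $B_{1/2}\subset G_j\subset B_2$, and $G_j\to B_1$ in $L^1$. On $\{\frac14\leq|y|\leq4\}$ the metrics $\gamma_j=\delta+h(\rho_jy)$ converge to $\delta$ in $C^2$. By \eqref{penal},
\[
P_{\gamma_j}(G_j)\leq P_{\gamma_j}(G)+C|G\Delta G_j|
\]
whenever $G\Delta G_j$ lies in a ball of a fixed small radius in this annulus.

The regularity theory for almost minimizers shows that, if sets with this uniform property converge in $L^1$ to a set with smooth boundary, then their boundaries are eventually graphs over that boundary and converge to it in $C^{1,\alpha}$ for some $\alpha>0$. This holds in every dimension; see \cite{SS,DS}, and \cite[Part III]{Maggi} for an exposition in the Euclidean case. So $\partial G_j$ is the radial graph of a function $u_j\to0$ in $C^{1,\alpha}$. Its $\gamma_j$-mean curvature is constant, and is uniformly bounded by the last inequality. By Schauder theory, $u_j$ is smooth and bounded in $C^{2,\alpha}$. Hence $u_j\to0$ in $C^2$.
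\end{proof}

\section{A balancing formula for CMC spheres}

We follow the Lyapunov--Schmidt reduction of \cite{BE,CE,EK1}. We work in a Sobolev space, so that \eqref{AF} suffices to control first derivatives in the parameters.

For large $\rho_*$, consider the convex set
\[
\mathcal U=\{z=(a,\rho)\in\R^n\times\R:\ \rho>\rho_*,\ |a|<\rho/4\}.
\]
A quantity $q$ depending on $z$ is said to be $O_1(\rho^s)$ if $|q|+\rho|\partial_zq|\leq C\rho^s$. For functions of $\theta\in S^{n-1}$, the derivative is taken at fixed $\theta$. Let $\Lambda_0$ and $\Lambda_1$ be the constants and the first spherical harmonics.

\begin{lm}\label{lm:LS}
There are $\delta_0,\rho_*>0$ such that for each $z\in\mathcal U$ there is exactly one $u=u_z\perp\Lambda_1$ with $\|u\|_{W^{2,2n}(S^{n-1})}\leq\delta_0$ for which the hypersurface $\Sigma_z$ parametrized by
\[
x_z(\theta)=a+\rho(1+u(\theta))\theta
\]
encloses volume $\omega\rho^n/n$ in $M$ and has mean curvature of the form
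\[
\rho H=H_0+b\cdot\theta,\qquad H_0\in\R,\quad b\in\R^n .
\]
The function $u_z(\theta)$ is smooth in $(z,\theta)$. Moreover, $u_z=O_1(\rho^{-\tau})$ in $W^{2,2n}$, hence in $C^1$, and $H_0=n-1+O_1(\rho^{-\tau})$.
\end{lm}

\begin{proof}
In the coordinate $y=(x-a)/\rho$, the metric $\rho^{-2}\hat g$ becomes
\[
\gamma=\delta+k,\qquad k(y)=h(a+\rho y).
\]
On $\{\frac12\leq|y|\leq2\}$ we have $\hat g=g$ and
\begin{equation}\label{kest}
\|k\|_{C^2}+\rho\|\partial_zk\|_{C^1}\leq C\rho^{-\tau}.
\end{equation}
Let $\Pi$ be the $L^2$-projection onto $(\Lambda_0\oplus\Lambda_1)^\perp$. For small $u\in W^{2,2n}\cap\Lambda_1^\perp$, let $\mathcal V$ be the volume enclosed by the graph of $u$, and define the smooth map
\[
T(u,z)=\big(\Pi(\rho H),\ \rho^{-n}\mathcal V-\omega/n\big)\in\Pi(L^{2n})\times\R .
\]
Let $T_0(u)$ be the corresponding map for Euclidean space. Then $T_0(0)=0$, and
\[
T_0'(0)v=\Big(-\Pi\big(\Delta v+(n-1)v\big),\ \int_{S^{n-1}}v\Big)
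\]
is an isomorphism.

The quantity $\rho H$ is affine in $\nabla^2u$. Its coefficients are smooth functions of $\theta$, $u$, $\nabla u$ and the values of $k$ and $\partial k$ at $(1+u)\theta$. The volume $\mathcal V$ differs from the Euclidean one by a constant plus the integral of $\sqrt{\det\hat g}-1$ over the enclosed domain. This difference is $O(\rho^{n-\tau})$, and its derivatives are boundary integrals. So \eqref{kest} shows that $T_1=T-T_0$ satisfies
\[
\|T_1\|+\|\partial_uT_1\|+\rho\|\partial_zT_1\|\leq C\rho^{-\tau}\qquad\text{for }\|u\|\leq\delta_0 .
\]
For small $\delta_0$ and large $\rho_*$, the map $u\mapsto u-T_0'(0)^{-1}T(u,z)$ is therefore a contraction of this ball. Its fixed point has norm $O(\rho^{-\tau})$. It is smooth by the implicit function theorem and elliptic regularity, and $\partial_zu_z=-(\partial_uT)^{-1}\partial_zT_1=O(\rho^{-1-\tau})$. Finally, $\rho H=n-1+O_1(\rho^{-\tau})$ in $L^{2n}$, and averaging gives the estimate for $H_0$.
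\end{proof}

Let $E_z\subset\R^n$ be the open domain bounded by $\Sigma_z$. If $z$ moves with velocity $\dot z=(\dot a,\dot\rho)$, then by Lemma \ref{lm:LS} the Euclidean normal speed of $\Sigma_z$ is
\begin{equation}\label{speed}
\dot\rho+\dot a\cdot\theta+O(\rho^{-\tau}|\dot z|).
\end{equation}
Enlarging $\rho_*$ and moving along a segment, we conclude that for $z,z'\in\mathcal U$,
\begin{equation}\label{nest}
\rho<\rho'\ \text{ and }\ |a'-a|\leq\tfrac23(\rho'-\rho)\quad\Longrightarrow\quad\overline{E_z}\subset E_{z'} .
\end{equation}

\begin{lm}\label{lm:recenter}
Let $\Sigma_j$ be CMC spheres which enclose volumes with radii $\rho_j\to\infty$. If $\rho_j^{-1}\Sigma_j\to S^{n-1}$ in $C^2$, then for large $j$ there is $a_j$ with $\Sigma_j=\Sigma_{(a_j,\rho_j)}$.
\end{lm}

\begin{proof}
For small $\xi\in\R^n$, write $\rho_j^{-1}\Sigma_j=\{\xi+(1+u_{j,\xi}(\theta))\theta\}$. Then $u_{j,\xi}=-\xi\cdot\theta+O(|\xi|^2)+o(1)$ in $C^2$. So for large $j$, the map $\xi\mapsto\xi+\frac n\omega\int u_{j,\xi}\,\theta\,d\theta$ sends a fixed small closed ball to itself. At a fixed point $\xi_j$ we have $u_{j,\xi_j}\perp\Lambda_1$, and the uniqueness in Lemma \ref{lm:LS} applies with $a_j=\rho_j\xi_j$.
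\end{proof}

The integration by parts in the next proof is a version of the one in \cite{CE,EK1}. We carry it out on $\Sigma_z$ itself, so that the error involves only first derivatives of the metric and can be differentiated.

\begin{pro}\label{pro:balance}
For large $\rho_*$ there is a smooth map $\Phi:\mathcal U\to\R^n$ which vanishes exactly when $\Sigma_z$ has constant mean curvature, and which satisfies
\begin{equation}\label{balance}
\Phi(z)=\int_{E_z}(x-a)\,\cR\,dx+O_1(\rho^{n-1-2\tau}).
\end{equation}
\end{pro}

\begin{proof}
We work in the coordinate $y$. Let $\Sigma$ be the rescaled hypersurface, and let $\nu$ and $dS$ be its Euclidean normal and area element. Define
\[
\Phi(z)=-2\rho^{n-1}\int_\Sigma(b\cdot\theta)\sqrt{\det\gamma}\;\nu\,dS .
\]
The integral equals $\frac\omega nb+O(\rho^{-\tau}|b|)$. So $\Phi(z)=0$ if and only if $b=0$.

Let $e$ be a constant unit vector. We have $\gamma(e,\nu_\gamma)\,dS_\gamma=\sqrt{\det\gamma}\,(e\cdot\nu)\,dS$, and the Lie derivative of $\gamma$ along $e$ is $\partial_ek$. The first variation formula gives
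\[
\int_\Sigma(H_0+b\cdot\theta)\sqrt{\det\gamma}\,(e\cdot\nu)\,dS=\frac12\int_\Sigma\tr_{\Sigma,\gamma}(\partial_ek)\,dS_\gamma .
\]
By Lemma \ref{lm:LS} and \eqref{kest}, the quantities $y-\theta$, $\nu-\theta$, $dS/d\theta-1$, $k$ and $\partial k$ are $O_1(\rho^{-\tau})$, uniformly on $\Sigma$. Since $\int_\Sigma e\cdot\nu\,dS=0$ and $H_0=n-1+O_1(\rho^{-\tau})$, it follows that
\begin{equation}\label{flux}
-\rho^{1-n}\,\Phi\cdot e=\int_\Sigma\big[\partial_e\tr k-(\partial_ek)(\nu,\nu)-(n-1)(\tr k)\,e\cdot\nu\big]dS+O_1(\rho^{-2\tau}).
\end{equation}

Put $U=\dv k-\nabla\tr k$, and define on all of $\R^n$
\[
\Xi_1=(\partial_e\tr k)\,y-(\partial_ek)(y,\cdot)-(n-1)(\tr k)\,e,\qquad\Xi_2=(y\cdot U)\,e-(e\cdot y)\,U .
\]
A direct computation gives
\[
\dv\Xi_1=-y\cdot\partial_eU,\qquad\dv\Xi_2=y\cdot\partial_eU-(e\cdot y)\dv U .
\]
On $\Sigma$ we have $y=\nu+O_1(\rho^{-\tau})$. So the integrand in \eqref{flux} is $(\Xi_1+\Xi_2)\cdot\nu+O_1(\rho^{-2\tau})$. As $\dv U=\rho^2\cR(a+\rho y)$, the divergence theorem yields
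\[
\int_\Sigma(\Xi_1+\Xi_2)\cdot\nu\,dS=-\rho^{1-n}\int_{E_z}e\cdot(x-a)\,\cR\,dx .
\]
This proves \eqref{balance}.
\end{proof}

\begin{cor}\label{cor:derivative}
Let $\mathcal K_z(\theta)=\rho^nR(x_z(\theta))$. As $\rho\to\infty$, uniformly on $\mathcal U$,
\begin{align}
\Phi(z)&=-\fm\,a+o(\rho),\label{Phi0}\\
\partial_z\Phi(\dot a,\dot\rho)&=-\fm\,\dot a+\int_{S^{n-1}}\mathcal K_z(\theta)\,(\dot\rho+\dot a\cdot\theta)\,\theta\,d\theta+o(1)|\dot z| .\label{Phi1}
\end{align}
\end{cor}

\begin{proof}
We have $B_{\rho/4}(0)\subset E_z\subset B_{3\rho}(0)$. By \eqref{totalR} and dominated convergence, $\int_{E_z}\cR=\fm+o(1)$ and $\int_{E_z}x\,\cR=o(\rho)$. This gives \eqref{Phi0}.

The derivative of the integral in \eqref{balance} is $-\dot a\int_{E_z}\cR$ plus the integral over $\Sigma_z$ of $(x-a)\cR$ times the normal speed \eqref{speed}. On $\Sigma_z$ we have $\cR=O(\rho^{-2-\tau})$ and $\cR-R=O(\rho^{-2-2\tau})$. We replace $x-a$ by $\rho\theta$, the area element by $\rho^{n-1}d\theta$, the speed by $\dot\rho+\dot a\cdot\theta$, and $\cR$ by $R$. The total error, including the derivative of the remainder in \eqref{balance}, is $O(\rho^{n-2-2\tau}|\dot z|)=o(1)|\dot z|$.
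\end{proof}

\section{Proof of Theorem \ref{mainthm}}

Part (1) is Proposition \ref{pro:shape}. For large $\rho_0\geq2\rho_*$, let
\[
\mathcal C=\{z\in\mathcal U:\ \rho>\rho_0,\ \Phi(z)=0\},\qquad V_0=\omega\rho_0^n/n .
\]
By part (1), Lemma \ref{lm:recenter} and Proposition \ref{pro:balance}, every isoperimetric region with volume radius $\rho>\rho_0$ is enclosed by $\Sigma_{(a,\rho)}$ for some $(a,\rho)\in\mathcal C$. In particular, every $\rho>\rho_0$ occurs in $\mathcal C$. By \eqref{Phi0},
\begin{equation}\label{asmall}
a=o(\rho)\qquad\text{on }\mathcal C .
\end{equation}

\begin{proof}[Proof of part {\rm(2)}]
Take $\rho_0$ so large that $|a|\leq10^{-3}\rho$ on $\mathcal C$. We call two distinct points $z,z'\in\mathcal C$ \emph{linked} if $|\rho-\rho'|\leq2|a-a'|$. We call $z$ \emph{bad} if it is linked to some point.

If $z$ is not bad, then every other $z'\in\mathcal C$ has $\rho'\neq\rho$, and $E_z$ and $E_{z'}$ are nested by \eqref{nest}. So it suffices to show that the radii $\rho$ of the bad points form a set of finite outer measure for $d\rho/\rho$. For bad $z$, put
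\[
d=d(z)=\sup\{|a-a'|:\ z'\text{ is linked to }z\}.
\]
Linked points satisfy $0<|a-a'|\leq10^{-3}(2\rho+2|a-a'|)$, so $0<d\leq\rho/250$. Define the shell
\[
\mathcal N(z)=E_{(a,\rho+4d)}\setminus E_{(a,\rho-4d)} .
\]

\textbf{Step 1.} We claim that
\begin{equation}\label{shell}
\frac{d(z)}{\rho}\leq\frac{6}{\fm}\int_{\mathcal N(z)}|\cR| .
\end{equation}
Let $z'$ be linked to $z$. Then $|a-a'|\leq d$ and $|\rho-\rho'|\leq2d$. By \eqref{nest}, both $E_z$ and $E_{z'}$ contain $E_{(a,\rho-4d)}$ and lie in $E_{(a,\rho+4d)}$. Hence $E_z\Delta E_{z'}\subset\mathcal N(z)$. Now subtract the identities \eqref{balance} at $z$ and $z'$. Since $|z-z'|\leq3|a-a'|$, we get
\[
0=(a'-a)\int_{E_z}\cR+\int(\mathbf 1_{E_z}-\mathbf 1_{E_{z'}})(x-a')\,\cR+O(\rho^{n-2-2\tau})\,|a-a'| .
\]
For large $\rho_0$ this implies $\frac{\fm}{2}|a-a'|\leq3\rho\int_{\mathcal N(z)}|\cR|$. Taking the supremum over $z'$ proves \eqref{shell}.

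\textbf{Step 2.} Let $I(z)=[\rho-16d,\rho+16d]$. We claim that bad points $z_1,z_2$ with disjoint intervals have disjoint shells. Say $\rho_2-\rho_1>16(d_1+d_2)$. Then $z_1$ and $z_2$ are not linked, since otherwise $\rho_2-\rho_1\leq2d_1$. Thus
\[
|a_2-a_1|\leq\tfrac12(\rho_2-\rho_1)\leq\tfrac23\big((\rho_2-4d_2)-(\rho_1+4d_1)\big).
\]
By \eqref{nest}, $E_{(a_1,\rho_1+4d_1)}\subset E_{(a_2,\rho_2-4d_2)}$, and the claim follows.

\textbf{Step 3.} Fix $T>\rho_0$ and consider the bad points with $\rho\leq T$. Vitali's covering lemma selects countably many of them, $z_i$, such that the $I(z_i)$ are disjoint and the intervals $[\rho_i-80d_i,\rho_i+80d_i]$ cover all bad radii up to $T$. As $80d_i\leq\rho_i/3$, Steps 1 and 2 give
\[
\sum_i\int_{\rho_i-80d_i}^{\rho_i+80d_i}\frac{d\rho}{\rho}\leq C\sum_i\frac{d_i}{\rho_i}\leq C\sum_i\int_{\mathcal N(z_i)}|\cR|\leq C\int_{\R^n}|\cR| .
\]
The bound does not depend on $T$. Letting $T\to\infty$ finishes the proof.
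\end{proof}

\begin{proof}[Proof of part {\rm(3)}]
Note that $2n(n-1)m=n\fm/\omega$. By \eqref{cond:unique}, there are $\kappa\in(0,n\fm/\omega)$ and $\eta>0$ such that $\mathcal K_z\leq\kappa$ whenever $|a|\leq\eta\rho$ and $\rho$ is large. For such $z$ and any unit vector $e$, \eqref{Phi1} gives
\[
e\cdot\partial_z\Phi(e,0)\leq-\fm+\kappa\int_{S^{n-1}}(e\cdot\theta)^2d\theta+o(1)=-\fm+\frac{\kappa\omega}{n}+o(1)\leq-c<0 .
\]
Integrating along segments, we obtain
\begin{equation}\label{monotone}
|\Phi(a,\rho)-\Phi(a',\rho)|\geq c\,|a-a'|\qquad\text{for }|a|,|a'|\leq\eta\rho .
\end{equation}
In view of \eqref{asmall}, for each large $\rho$ there is exactly one $a=a(\rho)$ with $(a,\rho)\in\mathcal C$. So the isoperimetric region is unique. By the implicit function theorem, $a(\rho)$ is smooth.
\end{proof}

\begin{proof}[Proof of part {\rm(4)}]
Since $c_n<2n(n-1)$, part (3) applies. Write $\dot a=da/d\rho$. Differentiating $\Phi(a(\rho),\rho)=0$ and using \eqref{Phi1}, we find
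\begin{equation}\label{ODE}
\fm\,\dot a=\int_{S^{n-1}}\mathcal K_z(\theta)\,(1+\dot a\cdot\theta)\,\theta\,d\theta+o(1)(1+|\dot a|).
\end{equation}
By \eqref{cond:foliate} and \eqref{asmall}, there is $q<1$ with $\sup|\mathcal K_z|\cdot\int_{S^{n-1}}|\theta_1|\leq q\,\fm$ for large $\rho$. Write $\dot a=se$ with $s\geq0$ and $|e|=1$. We take the scalar product of \eqref{ODE} with $e$ and pair $\theta$ with $-\theta$. Since
\[
\tfrac12\big(|1+s\,e\cdot\theta|+|1-s\,e\cdot\theta|\big)\leq\max\{1,s\},
\]
we get $s\leq q\max\{1,s\}+o(1)(1+s)$. Hence $s\leq q+o(1)$.

By \eqref{speed}, the spheres $\Sigma_{(a(\rho),\rho)}$ move with positive normal speed. As they also leave every compact set, they form a smooth foliation of the complement of a compact set.

Finally, the leaves constructed in \cite{Nerz,EK1} are CMC spheres which converge after rescaling to the centered unit sphere. By Schauder estimates the convergence holds in $C^2$. By Lemma \ref{lm:recenter}, each large leaf is $\Sigma_z$ for some $z\in\mathcal C$, and so it equals $\Sigma_{(a(\rho),\rho)}$.
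\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}

\begin{proof}[Proof of part {\rm(1)}]
We construct a rotationally symmetric metric whose centered spheres are unstable at all large volumes in $Z$.

The set $Z$ has an open neighborhood of finite measure for $dV/V$. So there is a smooth $\chi_Z:(0,\infty)\to[0,1]$ with $\chi_Z=1$ on $Z$ and $\int\chi_Z\frac{dV}{V}<\infty$. Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $[0,\frac12]$ and $\vartheta=1$ on $[1,\infty)$. For small $m>0$, put
\[
\beta(V)=\big(1+V^{-\frac1{2n}}\big)\chi_Z(V),\qquad\mu(V)=m\,\vartheta(V)\exp\Big(-\int_V^\infty\beta(v)\frac{dv}{v}\Big).
\]
Then $\mu$ is nondecreasing and tends to $m$. Let $r(V)=(nV/\omega)^{1/n}$ for $V\leq\frac12$, and continue $r$ as the solution of
\[
\omega r^{n-1}\frac{dr}{dV}=N,\qquad N=\sqrt{1-2\mu r^{2-n}} .
\]
If $m$ is small, the solution exists for all $V$, and $\frac12\leq N\leq1$. With $ds=dV/(\omega r^{n-1})$, the metric
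\[
g=ds^2+r^2g_{S^{n-1}}
\]
is smooth and complete on $\R^n$, and flat near the origin. The parameter $V$ is the volume of the centered ball. Since $r_s=N>0$, the centered spheres are strictly convex, and the maximum principle excludes closed minimal hypersurfaces.

We have $V=\omega r^n/n+O(r^2)$. Writing $\mu_r=d\mu/dr$, we compute, for large $r$ in the last formula,
\begin{equation}\label{radial}
R=2(n-1)\,r^{1-n}\mu_r\geq0,\qquad r\mu_r=\mu\beta\,\frac{\omega r^n}{NV}=n\mu\beta\,\big(1+O(r^{2-n})\big).
\end{equation}
So $R$ is integrable, and $\limsup r^nR=2n(n-1)m$.

Define $t=|x|$ by $dt/t=dr/(rN)$ and $t/r\to1$. Then $g=e^{2\varphi}\delta$ with $\varphi=\log(r/t)$. Since $r\mu_r$ is bounded,
\[
t\partial_t\varphi=N-1=-(m+o(1))\,t^{2-n},\qquad(t\partial_t)^2\varphi=O(t^{2-n}).
\]
Hence \eqref{AF} holds with $\tau=n-2$, and the mass is $m$. If $Z=\{e^j\}$, we may take
\[
\chi_Z(V)=\sum_{j\geq1}\chi_0\big(j^2(\log V-j)\big),
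\]
where $\chi_0\in C_c^\infty((-\frac12,\frac12))$ satisfies $0\leq\chi_0\leq1=\chi_0(0)$. Then $(V\partial_V)^k\beta=O((\log V)^{2k})$. By induction $(t\partial_t)^k\varphi=O(t^{2-n}(\log t)^{2k})$ for all $k$, which gives the stated decay of all derivatives.

On a centered sphere, the squared norm of the second fundamental form is $(n-1)r_s^2/r^2$, and $\operatorname{Ric}(\nu,\nu)=-(n-1)r_{ss}/r$. A first spherical harmonic $f$ has mean zero. The second variation of area at fixed volume in the direction $f$ is therefore
\[
\frac{n-1}{r^2}\big(1-r_s^2+rr_{ss}\big)\int f^2=\frac{n-1}{r^n}\,\big(n\mu-r\mu_r\big)\int f^2 .
\]
For $V\in Z$ we have $\beta\geq1+cr^{-1/2}$. So by \eqref{radial} this is negative for large $V\in Z$, and the centered ball of volume $V$ is not isoperimetric.

By Theorem \ref{mainthm}(1), an isoperimetric region of volume $V$ exists and has smooth connected boundary. It is not a centered ball, so it is not invariant under the connected group $SO(n)$. Its orbit therefore consists of infinitely many isoperimetric regions.
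\end{proof}

\begin{proof}[Proof of part {\rm(2)}]
Fix $m>0$ and $\kappa$ with $c_nm<\kappa<\min\{c,2n(n-1)\}\,m$. Approximating the sign of $\theta_1$, choose a smooth function $f$ on $S^{n-1}$ with
\begin{equation}\label{fchoice}
f(-\theta)=-f(\theta),\qquad|f|\leq1,\qquad\kappa\,\Big|\int_{S^{n-1}}f\,\theta\,d\theta\Big|>\fm .
\end{equation}
Choose an even function $\phi\in C_c^\infty((-1,1))$ with $|\phi''|\leq1$ and $\phi''(0)=-1$, and let $r_j=4^j$. Let $g$ be a metric on $\R^n$ which is given for large $|x|$ by
\[
g=\Big(1+\frac{2m}{n-2}|x|^{2-n}+\psi\Big)\delta,\qquad
\psi=\frac{\kappa}{n-1}\sum_{j\geq1}r_j^{1-n}\,\phi\Big(\frac{|x|-r_j}{\sqrt{r_j}}\Big)f\Big(\frac{x}{|x|}\Big).
\]
Then $\psi=O(|x|^{1-n})$, $\partial\psi=O(|x|^{\frac12-n})$ and $\partial^2\psi=O(|x|^{-n})$. At infinity $\cR=-(n-1)\Delta\psi$ and $R=\cR+O(|x|^{2-2n})$. On the $j$-th shell $\big||x|-r_j\big|\leq\sqrt{r_j}$, this gives
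\begin{equation}\label{Rshell}
r_j^nR=-\kappa\,\phi''\Big(\frac{|x|-r_j}{\sqrt{r_j}}\Big)f\Big(\frac{x}{|x|}\Big)+o(1).
\end{equation}
Since $\sum r_j^{-1/2}<\infty$, the scalar curvature is integrable. So $g$ is asymptotically flat with mass $m$, and $\limsup|x|^n|R|\leq\kappa$. By the proof of Theorem \ref{mainthm}(3), its large isoperimetric regions are unique and bounded by $\Sigma_{(a(\rho),\rho)}$.

We may use any $\tau$ in \eqref{tau}, and we take one with $n-1-2\tau<\frac12$. Green's formula and $\phi'(0)=0$ give
\[
\int_{B_{r_j}(0)}x\,\cR=(n-1)\int_{\{|x|=r_j\}}\psi\,\frac{x}{|x|}=O(1).
\]
Moreover, $|E_{(0,r_j)}\Delta B_{r_j}(0)|=O(r_j^{n-\tau})$ and $\cR=O(|x|^{-n})$. So \eqref{balance} yields
\[
\Phi(0,r_j)=O\big(1+r_j^{1-\tau}+r_j^{n-1-2\tau}\big)=o(\sqrt{r_j}).
\]
By \eqref{monotone}, $a(r_j)=o(\sqrt{r_j})$. Hence $|x|=r_j+o(\sqrt{r_j})$ on $\Sigma_{(a(r_j),r_j)}$, and \eqref{Rshell} shows that $\mathcal K_z=\kappa f+o(1)$ there.

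Equation \eqref{ODE} was derived from part (3) of Theorem \ref{mainthm} alone, so it applies here. Since $f$ is odd, $\int f\,(\dot a\cdot\theta)\,\theta\,d\theta=0$. It follows that
\[
\dot a(r_j)\to\frac{\kappa}{\fm}\int_{S^{n-1}}f\,\theta\,d\theta .
\]
By \eqref{fchoice}, the limit has length greater than one. So for large $j$, the normal speed \eqref{speed} takes both signs at $\rho=r_j$. Thus the isoperimetric boundaries with $\rho$ slightly larger than $r_j$ cross the one with $\rho=r_j$.
\end{proof}

\end{document}
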